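\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\newcommand{\scn}{\mathrm{sc}}
\newcommand{\Frob}{\mathrm{Frob}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\F{\mathbf{F}}
\def\A{\mathbf{A}}
\def\bP{\mathbf{P}}
\let\mf\mathfrak
\let\mc\mathcal
\let\ol\overline

\title{Bigness in degenerating families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Snowden and Wiles showed that a sufficiently irreducible compatible system has big residual image outside a set of primes of density zero. For systems coming from geometry, Larsen's maximality conjecture predicts that this set is finite. We prove the prediction, over any number field, for each member of a one-parameter family that degenerates at one place to a cusp with maximally unipotent monodromy. More generally, we prove maximality when the monodromy of the cusp is semiregular. We deduce an adelic open image theorem, and we show that over $\bP^1$ one bound for the exceptional primes serves a density one set of fibers. No automorphy and no relation to abelian varieties is assumed.
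\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F \subset \C$ be a number field, let $C$ be a smooth projective geometrically connected curve over $F$, let $U \subset C$ be a non-empty open set and let $f \colon X \to U$ be smooth and projective. Fix an integer $i$ and let $\Lambda$ be the degree $i$ integral cohomology of a complex fiber, modulo torsion. For each prime $\ell$ we have a representation $\rho_\ell$ of $\pi_1(U)$ on $\Lambda \otimes \Z_\ell$. A point $x \in U(K)$, where $K/F$ is finite, gives a compatible system $\{\rho_{x,\ell}\}$ of representations of the absolute Galois group $G_K$.

To apply the modularity lifting theorems of \cite{CHT} to such a system one must know that its residual images are \emph{big}. Snowden and Wiles \cite{SW} deduced bigness at a density one set of primes from a theorem of Larsen \cite{Lar}, which says that the $\ell$-adic image is as large as possible (\emph{nearly hyperspecial}) at such a set of primes. One expects the same at all but finitely many primes; this is Larsen's conjecture. The obstacle is that the image might shrink, at a sparse set of primes, into a semi-simple subgroup of maximal rank, such as $\SL_2 \times \SL_2 \subset \mathrm{Sp}_4$. In this paper we remove that obstacle for degenerate fibers, and we do so uniformly in the fiber.

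By Deligne, the Zariski closure of the topological monodromy group has semi-simple Lie algebra. Let $\mf g$ be a non-zero ideal of this $\Q$-algebra such that $\mf g_\ell=\mf g \otimes \Q_\ell$ is stable under $\pi_1(U)$ for all $\ell$. The whole algebra is always allowed. Let $G$ be the adjoint group of $\mf g$, let $\tau \colon G^{\scn} \to G$ be its universal cover and let
\[
\sigma_{x,\ell} \colon G_K \to \Aut(\mf g_\ell)
\]
be the action induced by $\rho_{x,\ell}$. We write $\sigma_x$ for the product of the $\sigma_{x,\ell}$.

Fix a cusp $c \in C(F)$ outside $U$, with local monodromy $\gamma$. Choose $e \ge 1$ so that $\gamma^e$ is unipotent and let $N$ be the component of $\log \gamma^e$ in $\mf g$. We assume throughout that $N$ is \emph{semiregular}: the identity is the only semi-simple element of $G(\C)$ fixing $N$. Every regular nilpotent element has this property.

Fix a finite set $S$ of primes away from which $C$, $C \setminus U$ and $f$ have good reduction. We say that $x$ \emph{degenerates} at a finite place $v$ of $K$ not above $S$ if $x \equiv c$ modulo $v$. We say that $x$ is \emph{generic} if $\rho_{x,\ell}(G_K)$ is open in $\rho_\ell(\pi_1(U))$ for at least one $\ell$. By Cadoret and Tamagawa \cite{CT}, all but finitely many points of bounded degree are generic. Our main results are as follows.

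\begin{theorem}
\label{main1}
Suppose that $x \in U(K)$ degenerates at $v$. Let $H_\ell$ be the identity component of the Zariski closure of $\sigma_{x,\ell}(G_K)$.
\begin{enumerate}
\item The group $H_\ell$ is semi-simple for every $\ell$ prime to $v$. In particular, $\sigma_{x,\ell}$ is a semi-simple representation.
\item For all but finitely many $\ell$, the group $\sigma_{x,\ell}(G_K) \cap H_\ell(\Q_\ell)$ is nearly hyperspecial.
\item If $x$ is generic then $H_\ell=G_{\Q_\ell}$ for every $\ell$ prime to $v$. If, moreover, $x$ degenerates at a place of a second residue characteristic, then $\sigma_x(G_K)$ contains $\tau(\Omega)$ for some compact open subgroup $\Omega$ of $G^{\scn}(\A_f)$.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{main2}
Suppose that $C=\bP^1$. There is one compact open subgroup $\Omega$ of $G^{\scn}(\A_f)$ such that $\sigma_x(G_F)$ contains $\tau(\Omega)$ for a density one set of $x \in U(F)$, ordered by height.
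\end{theorem}

\begin{corollary}
\label{main3}
Let $W \subset \Lambda \otimes \Q$ be a subspace on which $\mf g$ acts faithfully and absolutely irreducibly, and such that $W \otimes \Q_\ell$ is stable under $\pi_1(U)$ for all $\ell$. Let $r_{x,\ell}$ be the resulting representation of $G_K$.
\begin{enumerate}
\item Suppose that $x$ degenerates at some place, and that either $x$ is generic or $N$ has a single Jordan block on $W$. Then $\ol r_{x,\ell}(G_K)$ is big for all but finitely many $\ell$.
\item If $C=\bP^1$, there are a constant $\ell_0$ and a density one set of $x \in U(F)$ such that $\ol r_{x,\ell}(G_F)$ is big for all $x$ in this set and all $\ell>\ell_0$.
\end{enumerate}
\end{corollary}

These results fall short of Larsen's conjecture in general. They say nothing about a variety with potentially good reduction everywhere, or about a general hypersurface of large degree, whose degenerations are too mild.

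Over number fields, the conjecture was proved by Hui and Larsen for monodromy of type A \cite{HL1}, where there are no proper semi-simple subgroups of maximal rank, and for abelian and hyperk\"ahler varieties \cite{HL2}, where Faltings' theorems apply. That the rank cannot drop modulo large $\ell$ is due to Hui \cite{Hui}. For further density one results, see \cite{PSW} and \cite{BH}. The analogue of Theorem~\ref{main2} is known for elliptic curves \cite{Duke, Jones} and for abelian schemes \cite{Zyw}. Those proofs control the large primes by isogeny estimates, which are not available in higher weight.

The idea of obtaining a unipotent element from a place of bad reduction goes back to Serre's treatment of elliptic curves with non-integral $j$-invariant \cite{Ser1}. It was used by Hall \cite{Hall} for abelian varieties, and by Dettweiler, Reiter and Katz \cite{DR} and Yun \cite{Yun} for particular families with exceptional monodromy. Our use of tame inertia and class field theory follows \cite{Ser2}.

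\subsection{Outline of proof}

There are three steps.
\begin{enumerate}
\item The determinant of a Galois stable subspace of $\mf g$ has weight zero at every place, both $\ell$-adically and modulo large $\ell$. A non-zero solvable subalgebra would have positive weight at $v$. It follows that Galois stable subalgebras containing $N$ are semi-simple.
\item One well chosen Frobenius element shows that the conjugates of $N$ generate, modulo $\ell$, a subalgebra of maximal rank. Semiregularity then shows that they generate everything. We argue in an ultraproduct of finite fields, so that only Lie theory in characteristic zero is needed.
\item The resulting bound for $\ell$ depends only on congruence conditions on $x$ at two places. Most points of $\bP^1(F)$ satisfy one of finitely many such conditions, and Hilbert irreducibility handles the remaining primes.
\end{enumerate}

\subsection{Examples}

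For $n \ge 2$, consider the Dwork family
\[
X_0^{n+1}+\cdots+X_n^{n+1}=(n+1)\,t\,X_0 \cdots X_n,
\]
which is the source of the compatible systems in \cite{HSBT}. Let $W$ be the part of the primitive middle cohomology fixed by the diagonal symmetries. It has rank $n$, its monodromy algebra is $\mf{sp}_n$ or $\mf{so}_n$ according as $n$ is even or odd, and the monodromy at $t=\infty$ is a single Jordan block. Thus if $t$ lies in any number field and has a pole at a place prime to $n+1$, then $\ol r_{t,\ell}$ has big image for all but finitely many $\ell$. For $n$ even, a density one set of $t \in F$ have residual image containing $\mathrm{Sp}_n(\F_\ell)$ for every $\ell$ beyond a fixed bound.

The Hodge--Tate weights need not be distinct. Let $a>b \ge 3$ be odd. Take a primitive hypergeometric local system with rational coefficients whose monodromy at $c$ has characteristic polynomial $(T-1)^a(T+1)^b$. Its monodromy algebra is $\mf{so}_{a+b}$ \cite{BeH}, and it is of geometric origin \cite{Katz}, so it fits our setting after enlarging $F$ and shrinking $U$. The Jordan blocks of $N$ have sizes $a$ and $b$. The reductive centralizer of $N$ in $\mathrm{SO}_{a+b}$ is therefore $\{\pm 1\}$, and $N$ is semiregular. Here $b$ of the Hodge numbers are equal to two.

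\subsection{Notation and conventions}

Bigness is defined in \cite[Def.~2.5.1]{CHT}. Following \cite{SW}, a compact subgroup of a connected reductive group $H$ over $\Q_\ell$ is \emph{nearly hyperspecial} if its image in the adjoint group has hyperspecial preimage in $H^{\scn}(\Q_\ell)$. We write $\tau$ for any universal covering map. We put $\mf g_\Z=\mf g \cap \End(\Lambda)$ and identify the Lie algebra of $\Aut(\mf g)$ with $\mf g$. For a finite place $w$, we let $q_w$ be the size of the residue field and $\Frob_w$ any lift of arithmetic Frobenius. We fix an embedding $\ol\Q \to \ol\Q_\ell$ for each $\ell$.

\section{Elementary properties of semiregular elements}

In this section $\mf g$ is a semi-simple Lie algebra over an algebraically closed field of characteristic zero, $G$ is its adjoint group and $N \in \mf g$ is a semiregular nilpotent element.

\begin{lemma}
\label{lie-1}
A solvable subalgebra of $\mf g$ normalized by an $\mf{sl}_2$-triple containing $N$ is zero.
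\end{lemma}

\begin{proof}
Otherwise the last non-zero term of its derived series is an abelian subalgebra with the same property. Its algebraic hull is the product of a torus and a unipotent group, both normalized by the corresponding $\SL_2$. The torus is centralized by $\SL_2$, so it is trivial. The unipotent group is thus non-trivial, and by the Borel--Tits theorem its normalizer lies in a proper parabolic subgroup. The image of $\SL_2$ lies in a Levi factor of this parabolic. The center of that factor contains a non-trivial torus fixing $N$, which is impossible.
\end{proof}

\begin{proposition}
\label{lie-2}
Let $q>1$ be an integer and let $\phi$ be an automorphism of $\mf g$ with $\phi(N)=qN$. Let $\mf r$ be a non-zero solvable subalgebra stable under $\phi$ and $\ad N$. Then $\det(\phi \mid \mf r)=\zeta q^{a/2}$ for a root of unity $\zeta$ and an integer $a>0$.
\end{proposition}

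\begin{proof}
Choose an $\mf{sl}_2$-triple containing $N$. Let $\mu$ be its cocharacter and $\mf g=\bigoplus \mf g_j$ its grading, so that $N \in \mf g_2$. The filtration by the $\mf g_{\ge j}$ depends only on the line through $N$, so $\phi$ preserves it. The automorphism $\phi \cdot \mu(q^{1/2})^{-1}$ fixes $N$. Some power of it lies in $G$, and this power is unipotent because its semi-simple part fixes $N$. Hence the eigenvalues of $\phi$ on $\gr_j \mf g$ are $q^{j/2}$ times roots of unity. This gives the formula, with $a=\sum j \dim \gr_j \mf r$.

Now $\gr \mf r$ is a graded solvable subalgebra of $\gr \mf g=\mf g$, stable under $\ad N$. Its top exterior power is a line of weight $a$ in $\bigwedge^{\dim \mf r} \mf g$ that is killed by $N$. Thus $a \ge 0$. If $a=0$ then the triple fixes this line and so normalizes $\gr \mf r$, contrary to Lemma~\ref{lie-1}.
\end{proof}

\begin{lemma}
\label{lie-3}
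Let $\mf n \subset \mf h$ be semi-simple subalgebras of $\mf g$ of the same rank, with $N \in \mf n$. Then $\mf n=\mf h$.
\end{lemma}

\begin{proof}
Let $T \subset G$ be the torus given by a common Cartan subalgebra, and let $\Psi \subset \Phi$ be the two root systems. Since $\Psi$ is a closed subsystem, we have $\Z\Psi \cap \Phi=\Psi$ (Borel--de Siebenthal). If $\Psi \ne \Phi$, then $\Z\Psi$ is a proper subgroup of the character group of $T$. So some non-trivial element of $T$ centralizes $\mf n$, and in particular fixes $N$. This contradicts semiregularity.
\end{proof}

Call an automorphism of a Lie algebra \emph{separating} if its generalized $1$-eigenspace is abelian and each of its other eigenvalues is simple and is not a root of unity.

\begin{proposition}
\label{lie-4}
Let $\mf n \subset \mf h$ be semi-simple subalgebras of $\mf g$, with $N \in \mf n$. If a separating automorphism $\theta$ of $\mf h$ preserves $\mf n$, then $\mf n=\mf h$.
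\end{proposition}

\begin{proof}
Let $\mf t$ be the generalized $1$-eigenspace of $\theta$. Some power of the semi-simple part of $\theta$ is inner, and its fixed space is $\mf t$. So $\mf t$ contains a Cartan subalgebra of $\mf h$. The algebra $\mf t$ is abelian and normalizes each of the other eigenlines. As $\mf n$ is the sum of $\mf n \cap \mf t$ and some of these lines, $\mf t$ normalizes $\mf n$.

The normalizer of $\mf n$ is the sum of $\mf n$ and its centralizer. An element of the centralizer spans a solvable subalgebra normalized by any $\mf{sl}_2$-triple of $\mf n$ containing $N$, so it is zero by Lemma~\ref{lie-1}. Hence $\mf t \subset \mf n$, and Lemma~\ref{lie-3} applies.
\end{proof}

\section{Background on Galois representations in families}

We return to the setting of the introduction. Our assumption on $S$ means that, over $\mc O_F[1/S]$, the curve $C$ extends to a smooth proper curve, $C \setminus U$ to a finite \'etale divisor and $f$ to a smooth projective morphism over the complement. A place $w$ of $K$ is \emph{good} for $x$ if it is not above $S$ and $x$ meets no cusp modulo $w$. By Deligne, the eigenvalues of $\rho_{x,\ell}(\Frob_w)$ are then algebraic numbers, independent of $\ell$ prime to $w$, and all their conjugates have absolute value $q_w^{-i/2}$.

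\subsection{Degenerate places}

If $x$ degenerates at $v$, we let $m_v(x) \ge 1$ be the intersection multiplicity of $x$ and $c$ at $v$.

\begin{lemma}
\label{bg-1}
Suppose that $x$ degenerates at $v$ and that $\ell$ is prime to $v$. After conjugating $\sigma_{x,\ell}$ by an element of $\pi_1(U)$, its image contains $\exp(m_v(x) \ad N)$, and $\sigma_{x,\ell}(\Frob_v)(N)=q_v N$.
\end{lemma}

\begin{proof}
Let $R$ be the strict henselization of the model of $C_K$ at the reduction of $c$ modulo $v$, and let $t \in R$ be an equation for $c$. The generic point of $t=0$ has characteristic zero, so every \'etale cover of $R[1/t]$ is tame along it. By Abhyankar's lemma \cite[XIII.5.3]{SGA1}, the connected covers are obtained by extracting roots of $t$ of order prime to $v$. The fundamental group of $R[1/t]$ therefore acts on $\Lambda \otimes \Z_\ell$ through the closed group generated by a conjugate of $\gamma$, which we may take to be $\gamma$ itself.

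Since $t(x)$ has valuation $m=m_v(x)$, inertia at $v$ acts tamely, through the closed group generated by $\gamma^m$. Conjugation by $\Frob_v$ raises $\gamma^{me}$ to the power $q_v$. We now take logarithms and project to $\mf g_\ell$.
\end{proof}

We always normalize $\sigma_{x,\ell}$ in this way when working with a single $\ell$. This does not affect any of the assertions to be proved.

\subsection{A uniform bound for inertia}

We use the following theorem of Ochiai \cite{Och}. Let $Y$ be smooth and proper over a finite extension of $\Q_p$. Then an element of inertia has integral alternating trace on the Weil--Deligne representations attached to the groups $H^j(\ol Y,\Q_\ell)$. This holds for $\ell=p$ as well as for $\ell \ne p$.

\begin{lemma}
\label{bg-2}
There is an integer $E \ge 1$, depending only on $f$, with the following property. For every $K$, every $x \in U(K)$, every $\ell$ and every finite place of $K$, the eigenvalues of inertia on the Weil--Deligne representation of $\rho_{x,\ell}$ are $E$th roots of unity.
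\end{lemma}

\begin{proof}
Fix a projective embedding of the family. The smooth linear sections of its fibers have bounded Betti numbers. We prove the statement for all cohomology groups of all such sections $Y$, by induction on $d=\dim Y$. In degrees below $d$ we use a smooth hyperplane section and the weak Lefschetz theorem. In degrees above $d$ we use duality.

It remains to treat a root of unity $\zeta$ that is an eigenvalue of an element of inertia in degree $d$ and in no other degree. Its multiplicity in the alternating sum is non-zero. By Ochiai's theorem, applied to all powers of the element, the same holds for each conjugate of $\zeta$. So $[\Q(\zeta):\Q]$ is at most the sum of the Betti numbers of $Y$.
\end{proof}

\subsection{Determinants of stable subspaces}

Let $h$ be the narrow class number of $K$. For each finite place $w$, fix a totally positive generator $\varpi_w$ of $w^h$.

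\begin{proposition}
\label{bg-3}
There is a constant $B$ such that the following holds for all $\ell$ large in terms of $f$ and $K$. Let $x \in U(K)$ and let $\psi$ be the determinant of $G_K$ on a stable subspace of $\End(\Lambda) \otimes \F_\ell$. Then there are integers $n_\iota$ with $\vert n_\iota \vert \le B$, indexed by the embeddings $\iota \colon K \to \ol\Q$, such that
\[
\psi(\Frob_w)^{Eh}=\prod_\iota \iota(\varpi_w)^{n_\iota} \quad \text{in } \ol\F_\ell
\]
for every finite place $w$ prime to $\ell$.
\end{proposition}

\begin{proof}
By Lemma~\ref{bg-2}, $\psi^E$ is unramified at the finite places prime to $\ell$. Let $\lambda$ be a place above $\ell$. We may assume that $\ell$ is prime to $E$ and unramified in $K$. By the same lemma, inertia acts on the Weil--Deligne representation at $\lambda$ through a tame quotient of order dividing $E$. Hence $\rho_{x,\ell}$ becomes semi-stable over $L=K_\lambda(\ell^{1/E})$.

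If a representation of $G_L$ is semi-stable with Hodge--Tate weights in $[0,i]$, and $Ei<\ell-1$, then the tame inertia weights of its reduction lie in $[0,Ei]$; see \cite{Car, CS}. It follows that, on the inertia group of $L$, the character $\psi$ is a product of the fundamental characters of some level $s$, with exponents $b_j$ of absolute value at most $B=Ei \cdot (\operatorname{rank} \Lambda)^2$. We may take $s$ divisible by the residue degree $d$ of $\lambda$.

When $2B<\ell-1$ such an expression is unique. Since $\psi$ is fixed by the $\ell^d$th power map, we get $b_{j+d}=b_j$, and so we may take $s=d$. The level $d$ fundamental characters of $K_\lambda$ restrict to the $E$th powers of those of $L$. Write $\psi=\omega^a$ on the inertia group of $K_\lambda$, with $\omega$ one of these characters. Then $Ea \equiv \sum b_j \ell^j$ modulo $\ell^d-1$. Thus $\psi^E$ is a product of the fundamental characters of $K_\lambda$ with exponents $b_j$.

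By local class field theory, $\psi^E$ is therefore given on the units above $\ell$ by a product of powers of the embeddings $\iota$, with exponents bounded by $B$. The reciprocity law for $\varpi_w$ gives the formula.
\end{proof}

\subsection{Frobenius tori}

Let $M_{x,\ell}$ and $M_\ell$ be the Zariski closures of $\rho_{x,\ell}(G_K)$ and $\rho_\ell(\pi_1(U))$. The rank of an algebraic group is the dimension of a maximal torus. The ranks of these groups do not change when the representations are semi-simplified. We need three theorems of Serre.
\begin{itemize}
\item[(S1)] The rank $r(x)$ of $M_{x,\ell}$ is independent of $\ell$ \cite{Ser3}.
\item[(S2)] For a set of good places $w$ of positive density, the eigenvalues of $\Frob_w$ generate a multiplicative group of rank $r(x)$; see \cite{Ser3, LP1}. We call such places \emph{regular} for $x$.
\item[(S3)] Given finitely many primes $\ell$, there is a closed point $x$ such that the product of the $\rho_{x,\ell}$ has the same image as the product of the $\rho_\ell$. If $C=\bP^1$, this holds for all $x \in U(F)$ outside a thin set, and thin sets have density zero \cite{Ser4}.
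\end{itemize}
By (S1) and (S3), applied to pairs of primes, the rank $r$ of $M_\ell$ is also independent of $\ell$. We always have $r(x) \le r$, with equality if $x$ is generic.

\section{The $\ell$-adic monodromy algebra}

We let $\mf h_\ell \subset \mf g_\ell$ be the Lie algebra of $H_\ell$.

\begin{proposition}
\label{ladic}
Suppose that $x$ degenerates at $v$ and that $\ell$ is prime to $v$. Then $\mf h_\ell$ is semi-simple and contains $N$. If $r(x)=r$ then $\mf h_\ell=\mf g_\ell$.
\end{proposition}

\begin{proof}
We have $N \in \mf h_\ell$ by Lemma~\ref{bg-1}. Let $\mf r$ be the kernel of the Killing form of $\mf h_\ell$. It is a Galois stable ideal, and it is solvable by Cartan's criterion. Its determinant $\psi$ is a de Rham character, and so comes from an algebraic Hecke character. The numbers $\psi(\Frob_w)$ therefore have the same weight at all finite places $w$ prime to $\ell$. At a good place this weight is zero, because $\psi(\Frob_w)$ is a product of ratios of eigenvalues of $\rho_{x,\ell}(\Frob_w)$. If $\mf r \ne 0$, the weight at $v$ is non-zero, by Lemma~\ref{bg-1} and Proposition~\ref{lie-2}. So $\mf r=0$.

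If $r(x)=r$ then $M_{x,\ell}$ contains a maximal torus of $M_\ell$. The identity component of $M_\ell$ surjects onto $G_{\Q_\ell}$, so $\mf h_\ell$ has the same rank as $\mf g_\ell$. Now apply Lemma~\ref{lie-3}.
\end{proof}

\section{Maximality at large primes}

Let $\mf H_\ell$ be the lattice $\mf h_\ell \cap (\mf g_\Z \otimes \Z_\ell)$. This section is devoted to the next proposition. Its uniformity in $x$ is what leads to Theorem~\ref{main2}.

\begin{proposition}
\label{max-1}
Fix $K$ and two finite places $v$ and $w$ of $K$. There is a constant $\ell_1$ with the following property. Suppose that $x \in U(K)$ degenerates at $v$, that $w$ is regular for $x$, and that $\ell>\ell_1$ does not divide $m_v(x)$. Then $\mf H_\ell$ is the Lie algebra of an adjoint semi-simple group $\mc H$ over $\Z_\ell$, and the image of $G_K$ in $\Aut(\mf H_\ell)$ contains $\tau(\mc H^{\scn}(\Z_\ell))$.
\end{proposition}

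We first prove two lemmas. For large $\ell$, the element $N$ lies in $\mf H_\ell$. Let $\ol{\mf h}_\ell \subset \mf g_\Z \otimes \F_\ell$ be the reduction of $\mf H_\ell$, and let $\ol{\mf n}_\ell \subset \ol{\mf h}_\ell$ be the subalgebra generated by the Galois conjugates of $N$.

\begin{lemma}
\label{max-2}
Suppose that $x$ degenerates at $v$, that $w$ is regular for $x$, and that $\ell$ is large in terms of $f$, $K$, $v$ and $w$. Then $\ol{\mf n}_\ell=\ol{\mf h}_\ell$, and this algebra has non-degenerate Killing form.
\end{lemma}

\begin{proof}
Suppose that $(x_j,\ell_j)$ is a sequence of counterexamples with $\ell_j \to \infty$. We may assume that the $x_j$ all have the same reduction modulo $w$, so that the eigenvalues of $\Frob_w$ do not depend on $j$. Choose $s \ge 1$ so that the eigenvalues of $\Frob_w^s$ generate a torsion-free group. Let $Y \subset \ol\Q^\times$ be the finite set of their ratios. The only root of unity in $Y$ is $1$.

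Let $k$ be the ultraproduct of the fields $\ol\F_{\ell_j}$ along a non-principal ultrafilter. It is algebraically closed of characteristic zero, and our fixed embeddings give an embedding $\ol\Q \to k$. Extending scalars and taking ultraproducts, we obtain subalgebras $\mf n \subset \mf h$ of $\mf g \otimes k$, both containing the semiregular element $N$. Each element of $G_K$ gives an automorphism of $\mf g \otimes k$ preserving them. It suffices to show that $\mf n$ and $\mf h$ are semi-simple and equal, since the conclusion of the lemma then holds for some $j$.

We begin with semi-simplicity. Let $\mf r$ be the kernel of the Killing form of one of the two algebras. It is a solvable ideal of that algebra. It is also the ultraproduct of the corresponding kernels modulo $\ell_j$, and these are Galois stable. Let $\psi$ be its determinant. The integers $n_\iota$ of Proposition~\ref{bg-3} are bounded, so they are constant along the ultrafilter. Hence
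\[
\psi(\Frob_u)^{Eh}=\prod_\iota \iota(\varpi_u)^{n_\iota} \quad \text{in } k, \text{ for } u \in \{v,w\}.
\]
In particular, $\psi(\Frob_u)$ is algebraic. For $\alpha \in \ol\Q^\times$, let $\nu(\alpha)$ be the average of $\log \vert \alpha' \vert$ over the complex conjugates $\alpha'$ of $\alpha$. Then $\nu$ is a homomorphism and $\nu(\iota(\varpi_u))=h \log q_u/[K:\Q]$. We find
\[
\frac{\nu(\psi(\Frob_v))}{\log q_v}=\frac{\sum_\iota n_\iota}{E\,[K:\Q]}=\frac{\nu(\psi(\Frob_w))}{\log q_w}.
\]
The right side vanishes, since $\psi(\Frob_w)^s$ is a product of elements of $Y$. If $\mf r \ne 0$, the left side is positive, by Lemma~\ref{bg-1} and Proposition~\ref{lie-2}. Thus $\mf n$ and $\mf h$ are semi-simple.

We next show that $\theta=\Frob_w^s$ is separating on $\mf h$. Fix a large $j$ and put $x=x_j$ and $\ell=\ell_j$. The semi-simple part of $\rho_{x,\ell}(\theta)$ generates a Zariski dense subgroup of a torus of dimension $r(x)$. This torus is maximal in $M_{x,\ell}$, so its image is a maximal torus of the semi-simple group $H_\ell$. It follows that $\theta$ is separating on $\mf h_\ell$, and its eigenvalues there lie in $Y$.

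Since $\ell$ is large, the elements of $Y$ have distinct reductions. The generalized eigenspaces of $\theta$ on $\ol{\mf h}_\ell \otimes \ol\F_\ell$ are therefore the reductions of those in characteristic zero. Passing to the ultraproduct, we see that the eigenvalues of $\theta$ on $\mf h$ lie in $Y$, that those different from $1$ are simple, and that the generalized $1$-eigenspace is abelian. Proposition~\ref{lie-4} now gives $\mf n=\mf h$.
\end{proof}

The second lemma uses three known results.
\begin{itemize}
\item[(G1)] A finite free Lie algebra over $\Z_\ell$ with perfect Killing form is the Lie algebra of an adjoint semi-simple group over $\Z_\ell$ \cite{Vas2}.
\item[(G2)] If $\ell$ is large compared to $d$, the logarithms of the unipotent elements of a subgroup of $\GL_d(\F_\ell)$ span a Lie algebra. A subgroup generated by unipotent elements is determined by this algebra \cite[Thm.~A]{Nori}.
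\item[(G3)] If $\ell \ge 5$ and $\mc H^{\scn}$ is semi-simple and simply connected over $\Z_\ell$, then no proper closed subgroup of $\mc H^{\scn}(\Z_\ell)$ surjects onto $\mc H^{\scn}(\F_\ell)$ \cite{Vas1}.
\end{itemize}

\begin{lemma}
\label{max-3}
Let $\mc H$ be an adjoint semi-simple group over $\Z_\ell$ with Lie algebra $\mf H$, where $\ell$ is large compared to the rank of the module $\mf H$. Let $\Gamma$ be a closed subgroup of $\Aut(\mf H)$. Suppose that its reduction contains $\exp(\ad Z)$, where $Z \in \mf H/\ell$ is nilpotent and the $\Gamma$-conjugates of $Z$ generate $\mf H/\ell$. Then $\Gamma$ contains $\tau(\mc H^{\scn}(\Z_\ell))$.
\end{lemma}

\begin{proof}
Compare the group generated by the $\Gamma$-conjugates of $\exp(\ad Z)$ with the group $\tau(\mc H^{\scn}(\F_\ell))$. Both are generated by unipotent elements. As $\ell$ is large, the logarithm of a unipotent automorphism of $\mf H/\ell$ is an inner derivation. Both groups thus have Lie algebra $\ad(\mf H/\ell)$ in the sense of (G2), and so they are equal. The map $\tau$ is \'etale, so by Hensel's lemma $\tau^{-1}(\Gamma)$ surjects onto $\mc H^{\scn}(\F_\ell)$. We conclude by (G3).
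\end{proof}

\begin{proof}[Proof of Proposition~\ref{max-1}]
Lemma~\ref{max-2} and (G1) provide $\mc H$. We apply Lemma~\ref{max-3} with $Z=m_v(x)N$. Its hypotheses hold by Lemmas~\ref{bg-1} and \ref{max-2}, because $m_v(x)$ is prime to $\ell$.
\end{proof}

\section{Adelic images}

Put $A_\ell=\Aut(\mf g_\Z \otimes \Z_\ell)$. For large $\ell$, the lattice $\mf g_\Z$ defines semi-simple models of $G$ and $G^{\scn}$ over $\Z_\ell$, and we put $B_\ell=\tau(G^{\scn}(\Z_\ell))$. This is a normal subgroup of $A_\ell$. Its index is bounded in terms of the root system, so we may fix a common multiple $b$ of these indices.

Let $\Omega=\prod \Omega_\ell$ be a compact open subgroup of $G^{\scn}(\A_f)$. We write $\Omega^{(b)}$ for the closed subgroup generated by its $b$th powers. It is again open. Indeed, it is open at each $\ell$, and it is all of $G^{\scn}(\Z_\ell)$ at large $\ell$, since that group is generated by its pro-$\ell$ subgroups.

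\begin{proposition}
\label{adelic}
Let $\ell_1$ be large in terms of $\mf g_\Z$, and suppose that $\Omega_\ell=G^{\scn}(\Z_\ell)$ for $\ell>\ell_1$. Let $\Gamma$ be a closed subgroup of $\prod A_\ell$. Assume:
\begin{itemize}
\item For each $\ell>\ell_1$, the projection of $\Gamma$ to $A_\ell$ contains $B_\ell$.
\item The projection of $\Gamma$ to $\prod_{\ell \le \ell_1} A_\ell$ contains that of $\tau(\Omega)$.
\end{itemize}
Then $\Gamma$ contains $\tau(\Omega^{(b)})$.
\end{proposition}

\begin{proof}
Let $\ell>\ell_1$ and regard $B_\ell$ as a subgroup of the product. We claim that $B_\ell \subset \Gamma$. By \cite[Thm.~0.2]{LP2}, a composition factor of a closed subgroup of $A_p$ is abelian, or of Lie type in characteristic $p$, or of order bounded in terms of $\dim \mf g$. For large $\ell$, a simple group of Lie type in characteristic $\ell$ is none of these when $p \ne \ell$ \cite{Ser5}. So it is not a composition factor of the projection of $\Gamma$ to $\prod_{p \ne \ell} A_p$.

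By Goursat's lemma, it is then not a composition factor of $B_\ell/(B_\ell \cap \Gamma)$. The group $G^{\scn}(\F_\ell)$ is a product of quasi-simple groups of Lie type in characteristic $\ell$. Hence the normal subgroup $\tau^{-1}(B_\ell \cap \Gamma)$ surjects onto it, and (G3) proves the claim.

As $\Gamma$ is closed, it contains $\prod_{\ell>\ell_1} B_\ell$. Given $\omega \in \Omega$, choose $g \in \Gamma$ that agrees with $\tau(\omega)$ at the primes $\ell \le \ell_1$. Then $g^{-b}\tau(\omega^b)$ lies in $\prod_{\ell>\ell_1} B_\ell$, and so $\tau(\omega^b) \in \Gamma$.
\end{proof}

\section{Bigness for degenerating families}

We now assemble the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{main1}]
Part (1) and the first assertion of (3) are contained in Proposition~\ref{ladic}.

For (2), choose a place $w$ that is regular for $x$. Proposition~\ref{max-1} then applies to all but finitely many $\ell$. Let $\Gamma^\circ=\sigma_{x,\ell}(G_K) \cap H_\ell(\Q_\ell)$. The centralizer of $\mf h_\ell$ in $G$ is reductive and fixes $N$, so it is trivial. The index of $\Gamma^\circ$ in $\sigma_{x,\ell}(G_K)$ is thus at most the product of the orders of the outer automorphism groups of $\mf g$ and $\mf h_\ell$. This is bounded independently of $\ell$. The group $\mc H^{\scn}(\Z_\ell)$ is generated by pro-$\ell$ subgroups, so it has no proper open subgroup of index less than $\ell$. For large $\ell$, the image of $\Gamma^\circ$ in $\mc H(\Z_\ell)$ therefore contains $\tau(\mc H^{\scn}(\Z_\ell))$. Its preimage in $\mc H^{\scn}(\Q_\ell)$ is compact and contains the maximal compact subgroup $\mc H^{\scn}(\Z_\ell)$, so the two are equal.

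Finally, suppose that $x$ is generic and degenerates in two residue characteristics. Then $H_\ell=G_{\Q_\ell}$ for all $\ell$, and $\sigma_{x,\ell}(G_K)$ contains $B_\ell$ for all $\ell$ beyond some $\ell_1$. Consider the image of $G_K$ in $\prod_{\ell \le \ell_1} A_\ell$. It has an open subgroup whose component at each $\ell$ is a pro-$\ell$ subgroup of $G(\Q_\ell)$, and this subgroup is the product of its components. Each component is compact and Zariski dense in the semi-simple group $G_{\Q_\ell}$, and hence open. So Proposition~\ref{adelic} applies for a suitable $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
We may enlarge $S$ so that the model of $C$ is the standard one. The points of $\bP^1(F)$, ordered by height, are equidistributed modulo any non-zero ideal \cite{Pey}. By this and (S3), there is a generic point $x_0 \in U(F)$ that degenerates in two residue characteristics. By Theorem~\ref{main1}(3), the image of $\pi_1(U)$ in $\prod A_\ell$ contains $\tau(\Omega)$ for some compact open subgroup $\Omega=\prod \Omega_\ell$. We show that $\Omega^{(b)}$ has the required property.

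The condition $m_v(x)=1$ has density $(q_v-1)/(q_v^2+q_v)$, and the sum of these densities over all $v$ diverges. The condition $x \equiv x_0$ modulo $w$ has density $1/(q_w+1)$. By (S2), the sum of these densities over the places $w$ regular for $x_0$ also diverges. Conditions at distinct places are independent. So, given $\epsilon>0$, there are finite sets of places $P$ and $P'$, those in $P'$ being regular for $x_0$, such that a set of $x$ of density at least $1-\epsilon$ satisfies both of the following:
\begin{itemize}
\item $m_v(x)=1$ for some $v \in P$;
\item $x \equiv x_0$ modulo some $w \in P'$.
\end{itemize}

For such an $x$, the eigenvalues of $\Frob_w$ are those for $x_0$, so they generate a group of rank $r$. Hence $r(x)=r$ and $w$ is regular for $x$. By Propositions~\ref{ladic} and \ref{max-1}, there is a constant $\ell_1$, independent of $x$, such that $\sigma_{x,\ell}(G_F)$ contains $B_\ell$ for all $\ell>\ell_1$. We take $\ell_1$ large enough for Proposition~\ref{adelic}. By (S3), after discarding a set of $x$ of density zero, $G_F$ and $\pi_1(U)$ have the same image in $\prod_{\ell \le \ell_1} A_\ell$.

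Proposition~\ref{adelic} now shows that $\sigma_x(G_F)$ contains $\tau(\Omega^{(b)})$ for a set of $x$ of lower density at least $1-\epsilon$. The group $\Omega^{(b)}$ does not depend on $\epsilon$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main3}]
We use \cite[Prop.~6.1]{SW}. It says that an $n$-dimensional representation over $\Q_\ell$ has big residual image if three conditions hold: it is absolutely irreducible on every open subgroup; $\ell$ is large compared to $n$ and to the number of components of the Zariski closure $R$ of the image; and the image meets $R^\circ$ in a nearly hyperspecial subgroup.

Let $\ell$ be large. In every case $\mf h_\ell$ acts absolutely irreducibly on $W \otimes \Q_\ell$. This is clear if $\mf h_\ell=\mf g_\ell$. If $N$ has a single Jordan block, it is already true of an $\mf{sl}_2$-triple of $\mf h_\ell$ containing $N$.

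The kernel of $R \to \Aut(\mf g_\ell)$ consists of scalars. Since $i>0$, the character $\det r_{x,\ell}$ has infinite order. Thus the Lie algebra of $R$ is the sum of $\mf h_\ell$ and the scalars. By Schur's lemma, the component group of $R$ embeds in the outer automorphism group of $\mf h_\ell$, so its order is bounded in terms of $\dim W$. Finally, $R^\circ$ and $H_\ell$ have the same adjoint group, and $G_K$ contributes the same subgroup to it in both cases. The last condition therefore holds by Theorem~\ref{main1}(2) in case (1), and by Theorem~\ref{main2} in case (2).
\end{proof}

\end{document}
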